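\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Power Saving for Nonabelian Extensions of Interval Exchanges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\com}{\operatorname{com}}
\newcommand{\z}{\mathfrak z}
\newcommand{\ii}{\mathrm i}

\begin{document}
\maketitle
\setlength{\parindent}{0pt}
\setlength{\parskip}{5pt}

\begin{abstract}
\noindent
Let $G$ be any compact connected Lie group. We prove that every orbit of a typical simple $G$-extension of an interval exchange transformation equidistributes with a power saving. For observables with zero mean along the commutator subgroup the saving survives twisting by any frequency, so their spectral measures are H\"older. This carries the effective theory of Forni and Bufetov--Solomyak from the circle to nonabelian groups, without assuming the spectral gap conjecture for random tuples.
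\end{abstract}

\section{Introduction}
\subsection{\textit{The results and aim of the paper}}

Our aim is to prove polynomial bounds for ergodic sums of nonabelian extensions of interval exchange transformations (IETs).

Let $G$ be a compact connected Lie group with a bi-invariant metric. Let $T=(\lambda,\pi)$ exchange subintervals $I_1,\dots,I_n$ of $I=[0,1)$, where $n\geq2$ and $\pi$ is irreducible. A tuple $g\in G^n$ defines the function $\phi$ equal to $g_i$ on $I_i$, and the \textit{simple $G$-extension}
\[
T_\phi(x,y)=(Tx,\phi(x)y),\qquad (x,y)\in I\times G .
\]
We write $\|f\|_{\rm Lip}$ for the sum of $\sup|f|$ and the largest Lipschitz constant of $f$ on the sets $I_i\times G$. ``Almost every'' refers to Lebesgue measure in $\lambda$ and Haar measure in $g$.

\begin{Theorem}[Power saving]\label{main}
For almost every $(\lambda,g)$ there are $\delta>0$ and $C$ such that, for every $f$, every $(x,y)\in I\times G$ and every $N\geq1$,
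\[
\Big|\frac1N\sum_{t<N}f(T_\phi^t(x,y))-\int_{I\times G}f\Big|\leq C\|f\|_{\rm Lip}N^{-\delta}.
\]
\end{Theorem}

The second theorem concerns the nonabelian part of the spectrum. Put $G'=[G,G]$.

\begin{Theorem}[Twisted sums]\label{twisted}
For almost every $(\lambda,g)$ there are $\delta>0$ and $C$ with the following property. If $\int_{G'}f(x,hy)\,dh=0$ for all $(x,y)$, then for every $(x,y)$, every $\theta\in\mathbb R$ and every $N\geq1$,
\[
\Big|\frac1N\sum_{t<N}e^{\ii t\theta}f(T_\phi^t(x,y))\Big|\leq C\|f\|_{\rm Lip}N^{-\delta}.
\]
The spectral measure of $f$ gives every arc $J$ mass at most $C\|f\|_{\rm Lip}^2|J|^{2\delta}$.
\end{Theorem}

For semisimple $G$ this covers all functions with zero mean on the fibers. H\"older spectral measures give polynomial decay of the Ces\`aro averages of correlations \cite{La}, and functions of $x$ alone are treated in \cite{AFS}. So for semisimple $G$ and $\pi$ not of rotation class, a typical $T_\phi$ is weakly mixing at a polynomial rate.

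The case $n=2$ describes a quantum system driven by two unitaries.

\begin{Theorem}[Sturmian drives]\label{sturm}
For almost every slope and almost every pair $(A_0,A_1)\in SU(d)^2$ there are $\delta>0$ and $C$ with the following property. For every Sturmian sequence $w_1w_2\dots$ of that slope, the empirical measure of the products $A_{w_t}\cdots A_{w_1}$, $0\leq t<N$, is within $CN^{-\delta}$ of Haar measure in the Wasserstein distance $W_1$.
\end{Theorem}

In these theorems $\delta$ is not explicit and may depend on $(\lambda,g)$. They say nothing about a prescribed IET, such as the golden rotation.

\subsection{\textit{Overview of the previous results}}

Scheglov \cite{Sch} extended Rauzy--Veech induction to a map $\mathcal R$ on simple $G$-extensions, and used it to prove ergodicity and weak mixing of typical ones. His key observation is that $\mathcal R$ acts on $G^n$ by Nielsen maps, which preserve Haar measure. A typical renormalized tuple therefore cannot settle near a null set of degenerate tuples. That argument treats one representation of $G$ at a time, and \cite{Sch} does not consider rates.

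For the IET itself, power saving is due to Zorich \cite{Z2}, and the sharp exponents to Forni \cite{F1}. For the circle group, Forni \cite{F2} and Bufetov and Solomyak \cite{BS2} proved polynomial bounds for twisted integrals of translation flows. Avila, Forni and Safaee \cite{AFS} made the weak mixing theorem of \cite{AF} quantitative for IETs.

We know of no earlier power saving for a nonabelian connected group. Pilatowsky-Cameo, Dag, Ho and Choi \cite{PDHC} studied Fibonacci drives in $SU(d)$. They identified the limit of the time averages, assuming that it exists, and observed a power law numerically. Theorem \ref{sturm} proves such a law for typical Sturmian drives.

The difficulty is that a power saving needs one exponent for \textit{all} irreducible representations. The obvious source of such an exponent is a spectral gap for the tuple $g$. This is known for dense tuples with algebraic entries in simple groups \cite{BG,BdS}. For almost every tuple it is a conjecture of Gamburd, Jakobson and Sarnak \cite{GJS}, open even for $SU(2)$; see \cite{PS}. The unconditional gaps of \cite{Va} shrink as the representation grows.

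We avoid the conjecture by treating $g$ as a variable. A failure of cancellation then produces a function of $g$ that is almost invariant both under the tuple and under the Nielsen maps. We show that such a function has little mass outside a small set of tuples, uniformly in the representation (Section 4). As in \cite{Sch}, invariance of Haar measure keeps the renormalized tuple outside that set most of the time. Each visit to the complement then contributes a definite contraction (Section 5).

\subsection{Checklist of notations}

$\nu$, normalized Haar measure on $G$ or on a power of $G$

$\phi^t(x)=\phi(T^{t-1}x)\cdots\phi(x)$, the cocycle

$\Theta$, a finite-dimensional unitary representation, of dimension $d$

$|\Theta|$, one plus the norm of the highest weight of an irreducible $\Theta$

$\gamma$, a Rauzy path, with substitution $\sigma_\gamma$, matrix $B_\gamma$ and simplex $\Delta_\gamma$

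$\Gamma_\gamma$, the transformation of $G^n$ defined by $\gamma$

$M^{ij}_\gamma$, $D^{ij}_\gamma$, the entries of the twisted matrix and their normalizations

$\z(a)=\ker(1-\Ad a)\subseteq\mathfrak g$, with orthogonal projection $\pr_a$

\textbf{Remark on constants.} The letters $c$ and $C$ denote positive constants that may change from line to line. They never depend on $\Theta$, $\theta$, $N$ or the observable.

\section{Acknowledgements}

We record here the ideas taken from other work. The map $\mathcal R$, and the use of Haar invariance to avoid degenerate tuples, come from \cite{Sch}. The twisted matrices are the nonabelian form of the spectral cocycle of \cite{BS1}, and our second moment computation for characters is also in the spirit of that paper.

The torus directions of Dehn twists were used to prove ergodicity on character varieties by Goldman \cite{Go}, Pickrell and Xia \cite{PX}, and Goldman and Xia \cite{GX}. Lemma \ref{good} is a version of the infinitesimal transitivity in \cite{PX}.

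Excluding almost invariant vectors by excluding invariant measures on a space of directions is a classical device; see Burger \cite{Bu}. DeWitt and Dolgopyat \cite{DD} obtain essential spectral gaps for random diffeomorphisms from expansion of covectors. Section 4 is close to both in spirit.

\section{The Extended Rauzy-Veech Renormalization}

\subsection{\textit{Rauzy paths}}

We label the intervals by the letters $1,\dots,n$. We write $\pi$ as two rows, listing the intervals in order before and after the exchange. Let $i$ and $j$ be the last letters of the top and bottom rows. The Rauzy--Veech move has type $\mathsf t$ if $\lambda_i>\lambda_j$, and then $j$ is the loser. It has type $\mathsf b$ if $\lambda_i<\lambda_j$, and then $i$ is the loser.

For a path $\gamma$ in the Rauzy diagram, $\Delta_\gamma$ is the set of normalized length vectors whose induction begins with $\gamma$. The word $\sigma_\gamma(l)$ lists the intervals visited by the $l$-th induced subinterval before it returns. The corresponding $n$ towers partition $I$.

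A single move sends the loser to the word $ji$ and fixes the other letters. Moreover $\sigma_{\gamma\gamma'}=\sigma_\gamma\circ\sigma_{\gamma'}$, so each $\sigma_\gamma$ is an automorphism of the free group. Let $B^{ij}_\gamma$ be the number of letters $i$ in $\sigma_\gamma(j)$. Then $B_{\gamma\gamma'}=B_\gamma B_{\gamma'}$, and $B_\gamma$ dominates the identity matrix entrywise.

We use the following results of Rauzy, Veech and Zorich \cite{Ra,Ve,Z1}; see also \cite{Vi}.

\textbf{(R1)} Every Rauzy class contains a \textit{standard} vertex, where the first letter of each row is the last letter of the other. At every vertex there is a loop with positive matrix.

\textbf{(R2)} The normalized Lebesgue measure of $\Delta_\gamma$ is $\prod_j|\sigma_\gamma(j)|^{-1}$.

\textbf{(R3)} The normalized induction is conservative and ergodic for an invariant measure whose density is positive and continuous on each open simplex.

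\textbf{(R4)} Zorich's acceleration has an ergodic invariant probability equivalent to Lebesgue measure, and its matrices are log-integrable. Hence, for almost every $\lambda$, any fixed path occurs infinitely often, and the initial segment $\gamma$ ending with its $k$-th occurrence has $\log\|B_\gamma\|=O(k)$.

\subsection{\textit{Nielsen maps}}

For a word $p=p_1\cdots p_t$ put $g[p]=g_{p_t}\cdots g_{p_1}$. This extends to an anti-homomorphism on the free group.

\begin{defn}
The \textbf{Nielsen map} of $\gamma$ is $\Gamma_\gamma g=(g[\sigma_\gamma(j)])_{j=1}^n$.
\end{defn}

We have $\Gamma_{\gamma\gamma'}=\Gamma_{\gamma'}\circ\Gamma_\gamma$. The renormalization $\mathcal R$ of \cite{Sch} performs one move $\gamma$ on $(\lambda,\pi)$ and applies $\Gamma_\gamma$ to $g$.

\begin{Lemma}[\cite{Sch}]\label{haar}
Every $\Gamma_\gamma$ is a bijection preserving $\nu$.
\end{Lemma}
\begin{proof}
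A single move multiplies one coordinate by another.
\end{proof}

\subsection{\textit{Twisted matrices}}

\begin{defn}
For a representation $\Theta$ and $z\in U(1)^n$, the \textbf{twisted matrix} of $\gamma$ has entries
\[
M^{ij}_\gamma(g,z)=\sum_p z[p]\,\Theta(g[p]),
\]
where $p$ runs over the prefixes of $\sigma_\gamma(j)$ that are followed by the letter $i$. When $B^{ij}_\gamma>0$ we put $D^{ij}_\gamma=M^{ij}_\gamma/B^{ij}_\gamma$, so that $\|D^{ij}_\gamma\|\leq1$.
\end{defn}

We omit $z$ when $z=(1,\dots,1)$. Splitting a prefix of $\sigma_\gamma(\sigma_{\gamma'}(j))$ as $\sigma_\gamma(p')p$ gives
\begin{equation}\label{cocycle}
M^{ij}_{\gamma\gamma'}(g,z)=\sum_lM^{il}_\gamma(g,z)\,M^{lj}_{\gamma'}(\Gamma_\gamma g,\Gamma_\gamma z).
\end{equation}

If $\Theta$ is irreducible and $d\geq2$, write $\Theta\otimes\overline\Theta=1\oplus\Theta^\circ$. By Schur's lemma, $\Theta^\circ$ has no invariant vectors and factors through the semisimple group $G/Z(G)$.

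\begin{Lemma}\label{untwist}
Let $D^{\circ\,ij}_\gamma$ be the normalized entries for $\Theta^\circ$. Then for every $z$,
\[
\|D^{ij}_\gamma(g,z)\|^2\leq d^{-1}+\|D^{\circ\,ij}_\gamma(g)\|.
\]
\end{Lemma}
\begin{proof}
Let $v,v'$ be unit vectors. By Cauchy--Schwarz, $|\langle D^{ij}_\gamma(g,z)v,v'\rangle|^2$ is at most the average over $p$ of
\[
|\langle\Theta(g[p])v,v'\rangle|^2=\langle(\Theta\otimes\overline\Theta)(g[p])\,v\otimes\bar v,\;v'\otimes\bar v'\rangle .
\]
The trivial summand contributes $1/d$, and $\Theta^\circ$ contributes at most $\|D^{\circ\,ij}_\gamma(g)\|$.
\end{proof}

\section{Almost invariant functions of two Nielsen maps}

In Sections 4 and 5 the group $G$ is semisimple, of rank $r\geq1$. Consider the $\nu$-preserving maps of $G^2$
\[
\alpha(a,b)=(ba,b),\qquad \beta(a,b)=(a,ba).
\]

\begin{Theorem}\label{gap}
For every $\epsilon>0$ there are a Borel set $E_0\subseteq G^2$ with $\nu(E_0)>1-\epsilon$ and a constant $C$ with the following property. For every representation $(\Theta,V)$ without nonzero invariant vectors and every $F\in L^2(G^2,V)$,
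\begin{multline*}
\|1_{E_0}F\|^2\leq\epsilon\|F\|^2+C\big(\|F\circ\alpha-F\|^2+\|F\circ\beta-F\|^2\\
+\|\Theta(a)F-F\|^2+\|\Theta(b)F-F\|^2\big).
\end{multline*}
\end{Theorem}

To treat all representations at once we work on $G^3$, with coordinates $(a,b,y)$. The maps $\alpha,\beta$ act there, fixing $y$. We add the maps $\tau_a:y\mapsto ay$ and $\tau_b:y\mapsto by$, which fix $(a,b)$. All four maps preserve $\nu$ and the commutator $\com(a,b)=a^{-1}bab^{-1}$.

\begin{defn}
A pair $(a,b)$ is \textbf{transverse} if $\dim\z(a)=\dim\z(b)=r$ and
\[
\z(a)\cap\Ad(b)\z(a)=0=\z(b)\cap\Ad(a)\z(b).
\]
It is \textbf{good} if there is a finite set $\mathcal K\subseteq\mathbb Z$ containing $0$ such that $(a,ba^k)$ is transverse for all $k\in\mathcal K$, and $\mathfrak w=\sum_{k\in\mathcal K}\z(ba^k)$ has dimension at least $\dim G-r$.
\end{defn}

By Lemma \ref{good}, good pairs form an open set of full measure. Let $U$ be the union of its images under the group generated by $\alpha$ and $\beta$.

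Write tangent vectors to $G^3$ as $(X_1a,\,bX_2,\,X_3y)$, and identify them with $(X_1,X_2,X_3)\in\mathfrak g^3$. Up to an isomorphism of the target, the differential of $\com$ is
\begin{equation}\label{tangent}
(1-\Ad b^{-1})X_1+(1-\Ad a)X_2 .
\end{equation}
Its cokernel is $\z(a)\cap\z(b)$, so $\com$ is a submersion at good pairs, and hence on $U$. Each level set $\Sigma_h=U\cap\com^{-1}(h)$ is therefore a manifold of dimension $\dim G$, or empty. The coarea formula gives $\nu=\int\nu_h\,d\nu(h)$. Here $\nu_h$ is a smooth positive measure on $\Sigma_h$, invariant under $\alpha$ and $\beta$, and finite for almost every $h$.

\begin{Lemma}\label{nomeasure}
The cosphere bundle of $\Sigma_h\times G$ carries no nonzero finite measure invariant under $\alpha,\beta,\tau_a,\tau_b$.
\end{Lemma}

\begin{proof}
To each of the four maps $\tau$ we attach a subalgebra $\z_\tau$, a linear map $J_\tau$ from $\z_\tau$ to the tangent space of $\Sigma_h\times G$, and a linear map $Q_\tau$ in the opposite direction:
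\[
\begin{array}{c|c|c|c}
\tau&\z_\tau&J_\tau H&Q_\tau(X_1,X_2,X_3)\\ \hline
\alpha&\z(b)&(H,0,0)&\pr_bX_2\\
\beta&\z(a)&(0,H,0)&\pr_aX_1\\
\tau_a&\z(a)&(0,0,H)&\pr_aX_1\\
\tau_b&\z(b)&(0,0,H)&\pr_bX_2
\end{array}
\]
The iterate $\tau^k$ multiplies one coordinate by $a^k$ or $b^k$. Since $\sum_{m<k}\Ad a^m=k\pr_a+O(1)$ for fixed $a$, differentiation gives, at each point,
\begin{equation}\label{shear}
d\tau\,J_\tau=J_\tau,\qquad d\tau^k(v)=kJ_\tau Q_\tau v+O(1)\quad(k\to\infty).
\end{equation}

\textit{Step 1: $Q_\tau$ is onto at transverse pairs.} By \eqref{tangent}, the components $X_1$ of tangent vectors to $\Sigma_h$ fill the space
\begin{equation}\label{adm}
\big((1-\Ad b)\z(a)\big)^\perp .
\end{equation}
This space projects onto $\z(a)$ exactly when $\z(a)\cap(1-\Ad b)\z(a)=0$, and that follows from transversality. The argument for $X_2$ is the same.

\textit{Step 2: recurrence.} Let $m$ be a finite invariant measure. Suppose that a covector $\xi$ lies over a transverse pair and $\xi\circ J_\tau\neq0$. By Step 1, there is a tangent vector $v$ with $\xi(J_\tau Q_\tau v)\neq0$. The vectors $v_k=d\tau^kv-kJ_\tau Q_\tau v$ are tangent to $\Sigma_h\times G$, and they are bounded by \eqref{shear}. Also
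\[
(\tau^k_*\xi)(v_k)=\xi(v)-k\,\xi(J_\tau Q_\tau v).
\]
Thus $|\tau^k_*\xi|\to\infty$, while $|(\tau_*^k\xi)\circ J_\tau|$ is constant. So the function $|\xi\circ J_\tau|/|\xi|$ on the cosphere bundle is positive at $\xi$ and tends to $0$ along its orbit. By Poincar\'e recurrence such $\xi$ form an $m$-null set.

\textit{Step 3: spanning.} By Step 2 and invariance of $m$, almost every $\xi$ over a good pair has the following property: $\beta_*^k\xi$ annihilates the images of all four $J_\tau$, for every $k\in\mathcal K$. Hence $\xi$ annihilates
\begin{itemize}
\item the vectors $(0,H,0)$ with $H\in\z(a)$;
\item for each $H\in\mathfrak w$, a tangent vector of the form $(H,X_2,0)$;
\item the vectors $(0,0,H)$ with $H\in\z(a)+\mathfrak w$.
\end{itemize}
The first two families span a space of dimension at least $r+\dim\mathfrak w\geq\dim G$. This is the whole tangent space of $\Sigma_h$.

Next, $\mathfrak w$ is contained in the space \eqref{adm}, whose dimension is $\dim G-r$, so the two coincide. A vector orthogonal to $\z(a)+\mathfrak w$ therefore has the form $X=(1-\Ad b)H$ with $H\in\z(a)$. Then $|X|^2=2\langle X,H\rangle=0$. So $\z(a)+\mathfrak w=\mathfrak g$, and $\xi=0$, which is absurd.

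It follows that $m$ vanishes over the good pairs. By invariance it vanishes over $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Put $\mathcal E(f)=\sum_\tau\|f\circ\tau-f\|^2$, the sum being over the four maps. It suffices to prove
\begin{equation}\label{scalar}
\|1_{E_0\times G}f\|^2\leq\epsilon\|f\|^2+C\mathcal E(f)
\end{equation}
for all $f\in L^2(G^3)$ with $\int f\,dy=0$. Indeed, the desired inequality is additive over irreducible summands. For a nontrivial irreducible $\Theta$ and a unit vector $v$, Schur orthogonality identifies it with \eqref{scalar} for $f=\sqrt d\,\langle F(a,b),\Theta(y)v\rangle$.

Choose a compact set $U_1\subseteq U$ with $\nu(U_1)>1-\epsilon/2$. Recall the classical fact that almost every pair generates a dense subgroup of $G$. Fix $h$ such that $\nu_h$ is finite and $\nu_h$-almost every pair does so. Almost every $h$ qualifies.

We claim that \eqref{scalar} holds on $\Sigma_h\times G$, with $U_1$ in place of $E_0$ and with some constant $C(h)$. Otherwise there are unit vectors $f_j$, of zero mean in $y$, with $\mathcal E(f_j)\to0$ and $\|1_{U_1\times G}f_j\|^2>\epsilon$. Any weak limit is invariant under $\tau_a$ and $\tau_b$. It is then constant in $y$, hence zero. So $f_j\to0$ weakly. Lemmas \ref{nomeasure} and \ref{defect} show that $f_j\to0$ in $L^2$ of the compact set $(U_1\cap\Sigma_h)\times G$. This contradiction proves the claim.

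Take $C(h)$ to be the least admissible integer. It is a measurable function of $h$, because the inequality need only be tested on a countable, uniformly dense family of continuous functions on $G^3$ with zero mean in $y$. For large $C$, the set $E_0=U_1\cap\{C(\com(a,b))\leq C\}$ has measure greater than $1-\epsilon$. Integration over $h$ gives \eqref{scalar}.
\end{proof}

\section{Cancellation along a typical Rauzy path}

Fix $0<\epsilon\leq1/12$. In this section $(\Theta,V)$ is any representation without nonzero invariant vectors, and $z=(1,\dots,1)$.

\subsection{\textit{One site}}

Take a standard vertex. Rename the letters so that its top row starts with $1$ and ends with $n$. The paths $\hat\alpha=\mathsf t^{n-1}$ and $\hat\beta=\mathsf b^{n-1}$ are loops at this vertex, and
\[
\sigma_{\hat\alpha}(j)=j\,n\quad(j\neq n),\qquad \sigma_{\hat\beta}(j)=1\,j\quad(j\neq1),
\]
the remaining letter being fixed. Use the $\nu$-preserving coordinates
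\[
a=g_1,\qquad b=g_n,\qquad g_j'=a^{-1}g_jb^{-1}\quad(1<j<n).
\]
Then $\Gamma_{\hat\alpha}$ and $\Gamma_{\hat\beta}$ act on $(a,b)$ as $\alpha$ and $\beta$, and they fix every $g'_j$.

Choose a loop $q_0$ whose matrix has all entries at least $2$, and put $q=q_0\hat\beta$. Every word $\sigma_q(j)$ begins with $\sigma_{q_0}(1)$, which contains every letter. Put
\[
W=\{\hat\alpha\hat\beta,\ \hat\alpha\hat\alpha\hat\beta,\ \hat\beta\hat\alpha,\ \hat\beta\hat\beta\hat\alpha\},\qquad \omega_w=qwq\quad(w\in W).
\]
Let $u,v$ be positive left and right Perron eigenvectors of $B_q$ with $u^{\top}v=1$. Define
\[
s(w)=u^{\top}B_{\omega_w}v,\qquad Z^{ij}=\sum_{w\in W}\frac{B^{ij}_{\omega_w}}{s(w)^{n+1}},\qquad p^{ij}_w=\frac{B^{ij}_{\omega_w}}{Z^{ij}s(w)^{n+1}}.
\]

Let $\mathcal H=L^2(G^n,\operatorname{End}V)$, with the Hilbert--Schmidt norm on $\operatorname{End}V$. By Lemma \ref{haar}, the operators
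\[
(K^{ij}_\gamma F)(g)=D^{ij}_\gamma(g)\,F(\Gamma_\gamma g)\,D^{ij}_\gamma(g)^*
\]
have norm at most $1$ on $\mathcal H$.

\begin{Lemma}\label{site}
There are $\eta>0$ and $E\subseteq G^n$ with $\nu(E)>1-\epsilon$, both independent of $\Theta$, such that each operator
\[
\Phi^{ij}=e^{\eta1_E}\sum_{w\in W}p^{ij}_wK^{ij}_{\omega_w}
\]
has norm at most $e^{2\epsilon\eta}$ on $\mathcal H$.
\end{Lemma}

\begin{proof}
Let $\|F\|=1$, $\Psi=\sum_wp_w^{ij}K^{ij}_{\omega_w}F$ and $\rho=1-\|\Psi\|^2$. Write $F'\approx F''$ if $\|F'-F''\|\leq C\sqrt\rho$, with $C$ depending only on the fixed loops.

The vector $\Psi$ is a convex combination, with fixed positive coefficients, of the unit vectors
\[
F_{w,p,p'}(g)=\Theta(g[p])\,F(\Gamma_{\omega_w}g)\,\Theta(g[p'])^{-1}.
\]
Here $p,p'$ run over the prefixes of $\sigma_{\omega_w}(j)$ followed by $i$. The variance of this combination is $\rho$, so $F_{w,p,p'}\approx\Psi$ for all $w,p,p'$.

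Let $e$ be the prefix of $\sigma_{q_0}(1)$ preceding the first letter $i$. Any letter $m$ occurs at least twice in $\sigma_{wq}(j)$, so this word has a proper prefix of the form $\mathsf u\,m$. Both $p_1=\sigma_q(\mathsf u)e$ and $p_2=\sigma_q(\mathsf u\,m)e$ are prefixes of $\sigma_{\omega_w}(j)$ followed by $i$. Comparing $F_{w,p_1,p'}$ with $F_{w,p_2,p'}$ gives
\[
\Theta(g[e^{-1}\sigma_q(m)e])\Psi\approx\Psi .
\]
The words $e^{-1}\sigma_q(m)e$ form a basis of the free group, and the same argument works on the right. So for any fixed word $p$,
\begin{equation}\label{words}
\Theta(g[p])\Psi\approx\Psi\approx\Psi\,\Theta(g[p]).
\end{equation}
Together with $F_{w,p,p'}\approx\Psi$, this gives $F\circ\Gamma_{\omega_w}\approx\Psi$ for every $w\in W$.

Put $\Psi_1=\Psi\circ\Gamma_q^{-1}$ and $F_1=F\circ\Gamma_q$. Then $F_1\circ\Gamma_w\approx\Psi_1$ for $w\in W$, and so
\[
\Psi_1\circ\Gamma_{\hat\alpha}\approx F_1\circ\Gamma_{\hat\alpha\hat\beta}\circ\Gamma_{\hat\alpha}=F_1\circ\Gamma_{\hat\alpha\hat\alpha\hat\beta}\approx\Psi_1 .
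\]
In the same way $\Psi_1\circ\Gamma_{\hat\beta}\approx\Psi_1$. By \eqref{words}, also $\Theta(a)\Psi_1\approx\Psi_1\approx\Theta(b)\Psi_1$.

Under left multiplication $\operatorname{End}V$ has no invariant vectors. Apply Theorem \ref{gap} to $\Psi_1$ for each value of the $g_j'$, and integrate. With $E=\Gamma_q^{-1}\{(a,b)\in E_0\}$ we get $\|1_E\Psi\|^2\leq\epsilon+C_1\rho$, where $C_1$ does not depend on $\Theta$.

Choose $0<\eta\leq1/2$ with $(e^{2\eta}-1)C_1\leq1$. Then
\[
\|e^{\eta1_E}\Psi\|^2\leq1-\rho+(e^{2\eta}-1)(\epsilon+C_1\rho)\leq1+4\epsilon\eta\leq e^{4\epsilon\eta}.\qedhere
\]
\end{proof}

\subsection{\textit{Many sites}}

Successive Rauzy moves are not independent. We therefore surround the loops $\omega_w$ by long powers of $q$, which make the choices of $w$ nearly independent. This does not affect $\eta$, which is already fixed.

Put $\epsilon_1=\epsilon\eta/(4n+4)$. By the Perron--Frobenius theorem there is $L$ such that $B_q^L$ agrees entrywise, up to factors in $[e^{-\epsilon_1},e^{\epsilon_1}]$, with a multiple of $vu^\top$. Choose $R$ larger than the lengths of all the paths $\hat\beta q^L\omega_wq^L\hat\alpha$, and put
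\[
P^-=\hat\alpha^R\hat\beta q^L,\qquad P^+=q^L\hat\alpha\hat\beta^R,\qquad P_w=P^-\omega_wP^+ .
\]

\begin{defn}
A \textbf{site} in a Rauzy path is an occurrence of one of the four loops $P_w$.
\end{defn}

Distinct sites never overlap. Indeed, $P_w$ contains the run $\mathsf t^{R(n-1)}$ only at its beginning, and it ends with $\mathsf b$. So no site starts strictly inside another. Two sites cannot start at the same place, because no element of $W$ is a prefix of another.

The set $\Delta_*=\bigcup_w\Delta_{P_w}$ is relatively compact in the open simplex. By (R3) and Lemma \ref{haar}, the first return map $\mathcal S$ of $\mathcal R$ to $\Delta_*\times G^n$ preserves a probability $\mathbb P=\mu\times\nu$. The density of $\mu$ is bounded above and below.

The path followed during $k$ returns has the form
\begin{equation}\label{parse}
\gamma=P_{w_1}\zeta_1\cdots P_{w_k}\zeta_k ,
\end{equation}
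where the $\zeta_l$ are possibly empty loops containing no site. Since sites do not overlap, all choices of $w_l$ and $\zeta_l$ occur. The set of $\lambda$ following \eqref{parse} is $\Delta_\gamma^*=\bigcup_w\Delta_{\gamma P_w}$.

Regard $D^{ij}_k=D^{ij}_\gamma(g)$ as a function on $\Delta_*\times G^n$. Let $\mathcal N_k$ be the number of $0\leq l<k$ for which the tuple of $\mathcal S^l(\lambda,g)$ lies in $\Gamma_{P^-}^{-1}E$.

\begin{Theorem}\label{moment}
There is a constant $C$ such that for all $\Theta$, $i$, $j$ and $k\geq1$,
\[
\int_{\{\mathcal N_k\geq k/2\}}\|D^{ij}_k\|_{\rm HS}^2\,d\mathbb P\leq Cd\,e^{-\eta k/4}.
\]
\end{Theorem}

\begin{proof}
Fix $\zeta_1,\dots,\zeta_k$ and let $\mathbf w=(w_1,\dots,w_k)$ vary. Write
\[
\gamma=\gamma_0\,\omega_{w_1}\gamma_1\cdots\omega_{w_k}\gamma_k ,
\]
where the $\gamma_l$ do not depend on $\mathbf w$. Each $\omega_{w_l}$ has its own copy of $q^L$ on either side, and $vu^\top B_{\omega_w}vu^\top=s(w)vu^\top$. Hence each entry of $B_\gamma$, and of each $B_{\gamma P_w}$, equals $\prod_ls(w_l)$ times a number independent of $\mathbf w$, up to a factor $e^{\pm2k\epsilon_1}$. By (R2) there is $\Xi>0$, independent of $\mathbf w$, such that
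\begin{equation}\label{factor}
e^{-\epsilon\eta k/2}\leq\frac{\Leb(\Delta^*_\gamma)/B^{ij}_\gamma}{\Xi\prod_ls(w_l)^{-n-1}}\leq e^{\epsilon\eta k/2}.
\end{equation}

For a sequence of letters $\mathbf i=(i_1,j_1,\dots,i_k,j_k)$ put
\[
b(\mathbf i)=B^{ii_1}_{\gamma_0}B^{j_1i_2}_{\gamma_1}\cdots B^{j_kj}_{\gamma_k},\qquad
D_{\mathbf i,\mathbf w}=D^{ii_1}_{\gamma_0}D^{i_1j_1}_{\omega_{w_1}}D^{j_1i_2}_{\gamma_1}\cdots D^{j_kj}_{\gamma_k}.
\]
Each factor of $D_{\mathbf i,\mathbf w}$ is evaluated at the tuple renormalized along the preceding part of $\gamma$. By \eqref{cocycle}, $D^{ij}_\gamma$ is the convex combination of the $D_{\mathbf i,\mathbf w}$ with weights $b(\mathbf i)\prod_lB^{i_lj_l}_{\omega_{w_l}}/B^{ij}_\gamma$.

For fixed $\mathbf i$, the definitions and Lemma \ref{site} give
\begin{multline*}
\sum_{\mathbf w}\prod_lp^{i_lj_l}_{w_l}\int e^{\eta\mathcal N_k}\|D_{\mathbf i,\mathbf w}\|^2_{\rm HS}\,d\nu\\
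=\big\langle K^{ii_1}_{\gamma_0}\Phi^{i_1j_1}K^{j_1i_2}_{\gamma_1}\cdots\Phi^{i_kj_k}K^{j_kj}_{\gamma_k}\,\mathrm{Id},\ \mathrm{Id}\big\rangle_{\mathcal H}\leq d\,e^{2\epsilon\eta k}.
\end{multline*}
Now use convexity of the squared norm and both sides of \eqref{factor}:
\begin{align*}
\sum_{\mathbf w}\Leb(\Delta^*_\gamma)\int e^{\eta\mathcal N_k}\|D^{ij}_\gamma\|_{\rm HS}^2\,d\nu
&\leq d\,e^{5\epsilon\eta k/2}\;\Xi\sum_{\mathbf i}b(\mathbf i)\prod_lZ^{i_lj_l}\\
&=d\,e^{5\epsilon\eta k/2}\;\Xi\sum_{\mathbf w}B^{ij}_\gamma\prod_ls(w_l)^{-n-1}\\
&\leq d\,e^{3\epsilon\eta k}\sum_{\mathbf w}\Leb(\Delta^*_\gamma).
\end{align*}
Summing over the $\zeta_l$ gives $\int e^{\eta\mathcal N_k}\|D^{ij}_k\|^2_{\rm HS}\,d\mathbb P\leq Cd\,e^{3\epsilon\eta k}$. The theorem follows because $3\epsilon\leq1/4$.
\end{proof}

\section{Power saving for typical compact $G$-extensions}

Now $G$ is any compact connected Lie group. We apply Section 5 to $G/Z(G)$, of rank $r$. If $G$ is a torus, we define sites with $L=1$, and Lemma \ref{high} is vacuous.

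For almost every $\lambda$ the Rauzy path contains infinitely many sites. Let $\gamma^k$ be its initial segment up to the start of the $(k+1)$-st site. Let $I^k_j$ be the induced subintervals, and $h^k_j=|\sigma_{\gamma^k}(j)|$ their return times. Every site contains $q$, so by (R4) there is $C_0=C_0(\lambda)$ with
\begin{equation}\label{heights}
2^k\leq h^k_j\leq e^{C_0(k+1)}.
\end{equation}
The subscript $[k,2k]$ refers to the segment from the end of $\gamma^k$ to the end of $\gamma^{2k}$. Its twisted matrices are evaluated at $\Gamma_{\gamma^k}g$. All entries of $B_{[k,2k]}$ are at least $2^k$.

\subsection{\textit{All representations at once}}

\begin{Lemma}\label{high}
For almost every $\lambda$, and for $g$ outside a set of measure at most $64\epsilon$, there are $c,C>0$ with the following property. For every irreducible $\Theta$ with $d\geq2$ there is an integer $1\leq\ell\leq C\log d$ such that
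\[
\|D^{ij}_{[k,2k]}\|\leq e^{-ck}
\]
for all $i,j$, all $z\in U(1)^n$ and all positive multiples $k$ of $\ell$.
\end{Lemma}

\begin{proof}
Induction along $\gamma^0$ is projective in $\lambda$ and preserves $\nu$ in $g$. So we may assume that $\lambda\in\Delta_*$.

By Lemma \ref{haar}, $\int(1-\mathcal N_k/k)\,d\nu<\epsilon$ for every $\lambda$. By Birkhoff's theorem, $1-\mathcal N_k/k$ converges almost everywhere. Hence for almost every $\lambda$ the limit is at most $1/64$ outside a set of $g$ of measure at most $64\epsilon$. For the remaining $g$,
\begin{equation}\label{freq}
k-\mathcal N_k\leq k/32\quad\text{for all large }k .
\end{equation}

Put $\kappa=\eta/(4r+20)$. Let $\mathcal X_\ell$ be the set where $\mathcal N_\ell\geq\ell/2$ and $\|D^{\circ\,ij}_\ell\|>e^{-\kappa\ell}$ for some $i,j$ and some irreducible $\Theta$ with $2\leq d\leq e^{\kappa\ell}$. The representation $\Theta^\circ$ is determined by the $r$ coordinates of the highest weight of $\Theta|_{G'}$, and each coordinate is less than $d$. So at most $e^{r\kappa\ell}$ representations $\Theta^\circ$ occur, each of dimension at most $e^{2\kappa\ell}$. Theorem \ref{moment} and Chebyshev's inequality give
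\[
\mathbb P(\mathcal X_\ell)\leq Ce^{(r+4)\kappa\ell-\eta\ell/4}=Ce^{-\kappa\ell}.
\]
Apply the maximal ergodic inequality to $\mathcal S^\ell$, and then the Borel--Cantelli lemma in $\ell$. For almost every point, all large $\ell$ and all $m\geq1$, at most $m/16$ of the points $\mathcal S^{t\ell}(\lambda,g)$, $0\leq t<m$, lie in $\mathcal X_\ell$. Choose $\ell_0$ so that this holds for $\ell\geq\ell_0$, and \eqref{freq} holds for $k\geq\ell_0$.

Given $\Theta$, take $\ell=\max(\ell_0,\lceil\kappa^{-1}\log(2d)\rceil)$. Divide the returns into consecutive blocks of length $\ell$. Call a block \textit{successful} if its initial point satisfies $\mathcal N_\ell\geq\ell/2$ and lies outside $\mathcal X_\ell$. By Lemma \ref{untwist}, the normalized entries of a successful block have norm at most
\[
\big(d^{-1}+(2d)^{-1}\big)^{1/2}\leq d^{-1/5}
\]
for every $z$.

By \eqref{freq}, at most $m/8$ of the first $2m$ blocks have $\mathcal N_\ell<\ell/2$. At most $m/8$ of them start in $\mathcal X_\ell$. So at least $3m/4$ of the $m$ blocks making up $[m\ell,2m\ell]$ are successful. By \eqref{cocycle},
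\[
\|D^{ij}_{[m\ell,2m\ell]}\|\leq d^{-3m/20}.
\]
Since $\ell\leq C\log d$, this is at most $e^{-cm\ell}$.
\end{proof}

\begin{Lemma}\label{low}
For almost every $(\lambda,g)$ there is $C$ such that, for every nontrivial character $\Theta$, for $z=(1,\dots,1)$ and for all $i,j$ and $k\geq1$,
\[
|D^{ij}_{[k,2k]}|\leq C|\Theta|^{\dim G}2^{-k/4}.
\]
\end{Lemma}

\begin{proof}
Since $G$ is connected, $\Theta$ has infinite order. Distinct prefixes $p$ of a word have distinct lengths, so the functions $\Theta(g[p])$ are distinct characters of $G^n$. By orthogonality and Lemma \ref{haar},
\[
\int|D^{ij}_{[k,2k]}|^2d\nu=1/B^{ij}_{[k,2k]}\leq2^{-k}.
\]
Hence $\sum_{\Theta,k,i,j}|\Theta|^{-2\dim G}\,2^{k/2}|D^{ij}_{[k,2k]}|^2$ is integrable in $g$, and so it is finite almost everywhere.
\end{proof}

\subsection{\textit{Ergodic sums}}

For a function $\varphi:I\to\mathbb C$, Lipschitz on each $I_i$, put
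\[
S_N(x)=\sum_{t<N}e^{\ii t\theta}\varphi(T^tx)\,\Theta(\phi^t(x)).
\]

\begin{Theorem}\label{sums}
For almost every $(\lambda,g)$ there are $\delta,A,C>0$ such that
\[
\|S_N(x)\|\leq C|\Theta|^A\|\varphi\|_{\rm Lip}N^{1-\delta}
\]
for all $x$ and $N$, in each of the following cases:

1) $\Theta$ is irreducible with $d\geq2$, and $\theta$ is arbitrary;

2) $\Theta$ is a nontrivial character, and $\theta=0$;

3) $\Theta$ is trivial, $\theta=0$ and $\int\varphi=0$.
\end{Theorem}

\begin{proof}
The statement does not involve $\epsilon$, and $\epsilon$ is arbitrarily small. So it suffices to prove it for the pairs covered by Lemmas \ref{high} and \ref{low}. Assume that $\|\varphi\|_{\rm Lip}=1$.

Let $R_i$ be the value of $S_{h_i^k}$ at the left endpoint of $I^k_i$, so that $\|R_i\|\leq h^k_i$. The floors of the level $k$ towers have length at most $2^{-k}$, by \eqref{heights}. A passage through a level $2k$ tower is a succession of passages through level $k$ towers. Hence, with $z_i=e^{\ii\theta h_i^k}$,
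\begin{equation}\label{tower}
\Big\|S_{h^{2k}_j}(x)-\sum_iR_iM^{ij}_{[k,2k]}\Big\|\leq2^{-k}h^{2k}_j\qquad(x\in I^{2k}_j).
\end{equation}
Also $\sum_ih^k_iB^{ij}_{[k,2k]}=h^{2k}_j$. In cases 1 and 2, Lemmas \ref{high} and \ref{low} therefore give
\begin{equation}\label{pass}
\|S_{h^{2k}_j}(x)\|\leq C|\Theta|^{\dim G}e^{-ck}h^{2k}_j\qquad(x\in I^{2k}_j)
\end{equation}
for all positive multiples $k$ of $\ell$. In cases 2 and 3 we set $\ell=1$.

For case 3, note that $B_{[k,2k]}$ contains $k$ factors $B_q$. Each of them contracts the Hilbert projective metric by a fixed amount, and the other factors do not expand it. So the probability vectors $(h^k_iB^{ij}_{[k,2k]}/h^{2k}_j)_i$, for different $j$, agree up to $Ce^{-ck}$. By \eqref{tower}, all the averages $S_{h_j^{2k}}(x)/h^{2k}_j$ agree up to $Ce^{-ck}$. A weighted mean of these averages is $\int\varphi=0$, so \eqref{pass} holds again.

An orbit segment of length $N$ consists of complete passages through level $2k$ towers and at most two incomplete ones. The sum along each passage enters $S_N$ multiplied by a unitary operator. Thus
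\[
\|S_N(x)\|\leq2e^{C_0(2k+1)}+C|\Theta|^{\dim G}e^{-ck}N .
\]
Let $k$ be the largest multiple of $\ell$ with $e^{C_0(2k+1)}\leq\sqrt N$. Then $k\geq(4C_0)^{-1}\log N-\ell-1$. Since $e^\ell$ is bounded by a fixed polynomial in $|\Theta|$, the estimate follows when $k>0$. When $k\leq0$, $N$ itself is bounded by a fixed polynomial in $|\Theta|$, and the trivial bound suffices.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{twisted}]
Assume that $\int f=0$ and $\|f\|_{\rm Lip}=1$. For $0<s\leq1$, let $f_s$ be the right convolution of $f$, in the variable $y$, with a smooth bump of mass one at scale $s$. Then $|f-f_s|\leq s$ and $\int f_s=0$. Expand
\[
f_s(x,y)=\sum_\Theta(\dim\Theta)\operatorname{tr}\big(\hat f_s(x,\Theta)\Theta(y)\big).
\]
Integration by parts with the Laplacian of $G$ shows that, for each $m$, the entries of $\hat f_s(\cdot,\Theta)$ have Lipschitz norm at most $C_m(s|\Theta|)^{-2m}$.

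Since $T^t_\phi(x,y)=(T^tx,\phi^t(x)y)$, Theorem \ref{sums} applies to each entry. The dimension of $\Theta$ grows polynomially in $|\Theta|$, so for large $m$ the resulting series converges. The ergodic average of $f$ is therefore at most $s+Cs^{-2m}N^{-\delta}$ in modulus. The choice $s=N^{-\delta/(2m+1)}$ proves Theorem \ref{main}, with a smaller $\delta$.

Under the hypothesis of Theorem \ref{twisted}, $f_s$ also has zero mean along $G'$. One-dimensional representations are trivial on $G'$, so they do not occur in the expansion. Only case 1 of Theorem \ref{sums} is then needed, and the same argument works for every $\theta$.

Finally, the squared $L^2$ norm of the twisted sum is the integral of $|\sum_{t<N}e^{\ii t(\theta+\theta')}|^2$ against the spectral measure of $f$ in the variable $\theta'$. This kernel is at least $cN^2$ for $|\theta+\theta'|\leq1/N$. So every arc of length $2/N$ has mass at most $CN^{-2\delta}$.
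\end{proof}

\begin{proof}[Proof of Theorem \ref{sturm}]
Every finite prefix of a Sturmian sequence is the itinerary of some point $x$ under the exchange of two intervals with that slope. Apply Theorem \ref{main} with $y=1$ to Lipschitz functions of $y$ alone, and use Kantorovich duality.
\end{proof}

\subsection{Open problems}

\textbf{Problem 1.} Does Theorem \ref{main} hold over every IET of periodic type, in particular for the Fibonacci drive of \cite{PDHC}? Our proof averages over the choices of $w$ at the sites, and a periodic path offers no such choice.

\textbf{Problem 2.} Can $\delta$ be chosen to depend only on $G$ and $\pi$? The constant of Theorem \ref{gap} is obtained by compactness on each level set of the commutator, so our argument does not control it.

\section{Appendix}

\subsection{Defect measures}

We use the following theorem of G\'erard \cite{Ge} and Tartar \cite{Ta}. Let $f_j\to0$ weakly in $L^2$ of a manifold with a smooth positive measure. Then there are a subsequence and a positive Radon measure $m$ on the cosphere bundle such that
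\[
\langle Af_j,f_j\rangle\to\int\sigma_A\,dm
\]
for every classical pseudodifferential operator $A$ of order zero with compactly supported kernel. Here $\sigma_A$ is the principal symbol.

\begin{Lemma}\label{defect}
Suppose that finitely many measure-preserving diffeomorphisms $\tau$ of such a manifold have no common nonzero finite invariant measure on the cosphere bundle. If $f_j\to0$ weakly in $L^2$ and $\|f_j\circ\tau-f_j\|\to0$ for each $\tau$, then $f_j\to0$ in $L^2$ of every compact set.
\end{Lemma}

\begin{proof}
Let $m$ be the measure associated with a subsequence. Taking for $A$ multiplication by cutoff functions shows that $m$ is finite. For every $A$,
\[
\langle A(f_j\circ\tau),f_j\circ\tau\rangle-\langle Af_j,f_j\rangle\to0 .
\]
Conjugation by $\tau$ transports the principal symbol by the induced map of the cosphere bundle. So $m$ is invariant, and hence zero. Taking cutoff functions again gives local convergence along the subsequence. Every subsequence has such a further subsequence, which proves the lemma.
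\end{proof}

\subsection{Good pairs}

\begin{Lemma}\label{good}
If $G$ is semisimple, good pairs form an open subset of $G^2$ of full measure.
\end{Lemma}

\begin{proof}
For $a\in G$ put $p_a(s)=\det(s-\Ad a)/(s-1)^r$. The operator $p_a(\Ad a)$ is analytic in $a$. It is a nonzero multiple of $\pr_a$ when $\dim\z(a)=r$, and it vanishes otherwise. So, for fixed $\mathcal K$, each condition defining a good pair is a lower bound on the rank of an analytic matrix function on the connected manifold $G^2$. Such a condition is open, and it holds almost everywhere if it holds at one point.

Fix a maximal torus with Lie algebra $\mathfrak t$, and let $x\in\mathfrak g$ have all root components $x_\psi$ nonzero. Then $H\mapsto[x,H]$ is injective from $\mathfrak t$ to $\mathfrak g/\mathfrak t$. So $\mathfrak t\cap\Ad(\exp sx)\mathfrak t=0$ for small $s\neq0$. By symmetry, almost every pair is transverse. Since $\beta$ preserves $\nu$, for almost every $(a,b)$ all the pairs $(a,ba^k)$ are transverse.

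It remains to satisfy the dimension condition at one point. We first prove its Lie algebra version over $\mathbb C$. Write $\z(x)$ for the centralizer of $x\in\mathfrak g_{\mathbb C}$, and call $x$ regular if $\dim\z(x)=r$. We use two classical facts. The nonregular elements have codimension $3$ \cite{Vd}. The gradients of the basic invariant polynomials $p_1,\dots,p_r$ form a basis of $\z(x)$ at every regular $x$ \cite{Ko}.

For $x$ in a nonempty Zariski open set, all $x_\psi$ are nonzero, and the set of $H\in\mathfrak t_{\mathbb C}$ with $x+H$ nonregular is empty or has codimension at least $3$. Fix such an $x\in\mathfrak g$, and let $\Omega\subseteq\mathfrak t_{\mathbb C}$ be the complement of that set.

\textit{Claim. If $y\in\mathfrak g_{\mathbb C}$ is orthogonal to $\z(x+H)$ for all $H\in\Omega$, then $y\in[x,\mathfrak t_{\mathbb C}]$.}

Consider the equation $[x+H,u(H)]=y$. On $\Omega$ the operator $\operatorname{ad}(x+H)$ has constant rank, and $y$ lies in its image. So the equation has local regular solutions, which differ by sections of the trivial bundle spanned by the $\nabla p_l(x+H)$. The complement of $\Omega$ has codimension at least $3$, so $H^1(\Omega,\mathcal O)=0$ and regular functions on $\Omega$ are polynomials. Hence there is a polynomial solution $u$.

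Take a solution of least degree $m$, with homogeneous parts $u_m,u_{m-1},\dots$. The terms of degree $m+1$ give $[H,u_m]=0$, so $u_m$ takes values in $\mathfrak t_{\mathbb C}$. If $m\geq1$, the terms of degree $m$ give $[x,u_m]+[H,u_{m-1}]=0$. Since $x_\psi\neq0$, every root $\psi(H)$ then divides $\psi(u_m(H))$.

We now use Saito's argument \cite{Sa}. The determinant of any $r$ polynomial vector fields on $\mathfrak t_{\mathbb C}$ with this divisibility property is divisible by $\prod_{\psi>0}\psi$. The fields $\nabla p_l$ have the property, and their determinant is a nonzero multiple of this product. By Cramer's rule, $u_m=\sum f_l\nabla p_l$ with homogeneous polynomials $f_l$. Subtracting $\sum f_l(H)\nabla p_l(x+H)$ from $u$ gives a solution of lower degree, a contradiction. So $u$ is a constant in $\mathfrak t_{\mathbb C}$ and $y=[x,u]$. This proves the claim.

By the claim, the spaces $\z(x+H)$, $H\in\Omega$, span a space of dimension at least $\dim G-r$. Real points are Zariski dense in $\Omega$, so finitely many $H_l\in\Omega\cap\mathfrak t$ suffice. Put $b=\exp(sx)$. Since
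\[
b\exp(sH_l)=\exp\big(s(x+H_l)+O(s^2)\big),
\]
the spaces $\z(b\exp(sH_l))$ converge to $\z(x+H_l)$ as $s\to0$. For small $s\neq0$ they have dimension $r$, and their sum has dimension at least $\dim G-r$. Finally, let $a$ generate a dense subgroup of the torus, and approximate each $\exp(sH_l)$ by a power of $a$. The pair $(a,b)$ then satisfies the dimension condition.
\end{proof}

\end{document}
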